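\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Ker}{\mathsf{Ker}\,}
\newcommand{\Coker}{\mathsf{Coker}\,}
\newcommand{\rad}{\mathsf{rad}\,}
\newcommand{\add}{\mathsf{add}\,}
\newcommand{\dhom}{\mathsf{hom}}
\newcommand{\dext}{\mathsf{ext}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{\textbf{On $\tau$-tilting finite tame and\\ locally simply connected algebras}}
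\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a tame algebra is $\tau$-tilting finite if and only if it has finitely many bricks in each dimension, if and only if its $g$-vector fan contains every lattice point. This settles the second brick-Brauer--Thrall conjecture and Demonet's conjecture for tame algebras, and the proof gives a criterion in terms of quadratic forms. The same results hold for every triangular algebra, tame or wild, whose closed walks of length at most $7$ are null-homotopic. Wang's theorem that $\tau$-tilting finite simply connected algebras are representation-finite is extended to all triangular algebras whose fundamental group is not a non-trivial free group. This condition on the group is optimal.

\medskip
\noindent\textbf{Keywords:} $\tau$-tilting finite, bricks, tame algebras, simply connected algebras.
\end{abstract}

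\section{Introduction}
Throughout, $K$ is an algebraically closed field, algebras are basic finite-dimensional $K$-algebras, and modules are finite-dimensional right modules. Representation-finite algebras are counted among the tame ones.

The $\tau$-tilting theory of Adachi, Iyama and Reiten \cite{AIR} is built on $\tau$-rigid modules, that is, modules $M$ with $\Hom_A(M,\tau M)=0$. An algebra $A$ is $\tau$-tilting finite if it has finitely many indecomposable $\tau$-rigid modules up to isomorphism. By Demonet, Iyama and Jasso \cite{DIJ}, this happens exactly when $A$ has finitely many bricks, where a brick is a module with endomorphism ring $K$.

For several classes of algebras, $\tau$-tilting finiteness is known to force representation-finiteness. Examples are gentle algebras \cite{Pl}, skew-gentle algebras \cite{GL}, and tilted and cluster-tilted algebras \cite{Z}. Our starting point is the theorem of Wang \cite[Theorem 3.4]{W} that the same is true for simply connected algebras.

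\paragraph{1.1 Motivations.} Wang's argument detects $\tau$-tilting infiniteness by a critical subcategory. Such a subcategory supplies two witnesses: infinitely many bricks of one dimension, and a zero of a quadratic form. Without simple connectedness, $\tau$-tilting finite algebras need not be representation-finite, but one may still ask for these witnesses. We therefore compare the following conditions on an algebra $A$.
\begin{description}\setlength{\itemsep}{-2pt}
\item[(F1)] $A$ is $\tau$-tilting finite.
\item[(F2)] $A$ has finitely many bricks of each dimension, up to isomorphism.
\item[(F3)] $A$ is $E$-finite: its $g$-vector fan contains every lattice point.
\item[(F4)] $A$ is positive: for every algebra $\Lambda=e(A/J)e$, with $J$ an ideal and $e$ an idempotent, the Cartan form of $\Lambda$ is positive on the non-zero points of a certain rational cone $\R_\Lambda$ (Definition \ref{def-positive}).
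\end{description}
Each condition implies the next (Proposition \ref{chain}). The implication (F2)$\Rightarrow$(F1) is the second brick-Brauer--Thrall conjecture of Mousavand \cite{Mo}, see also \cite{STV}. The stronger implication (F3)$\Rightarrow$(F1) is Demonet's conjecture \cite[Question 3.49]{De}.

The first conjecture is known, among other cases, for special biserial algebras \cite{STV} and for algebras whose Krull--Gabriel dimension is defined \cite{Sc}; we refer to the survey \cite{MP3}. Mousavand and Paquette \cite{MP5} recently proved (F2)$\Rightarrow$(F3) for all algebras, after Pfeifer \cite{Pf} had treated $E$-tame algebras. What remains is to find a lattice point outside the fan. To our knowledge, both conjectures have been open even for tame algebras.

\paragraph{1.2 Main results.} We call a connected triangular algebra \emph{locally simply connected} if it has a presentation $KQ/I$ in which every closed walk of length at most $7$ is null-homotopic. This class contains all simply connected algebras. It also contains every connected triangular algebra whose quiver has no cycle of length at most $7$ in its underlying graph, whatever the relations are.

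\begin{theorem}[Theorems \ref{thm-tame} and \ref{thm-local}]\label{intro-1}
Let $A$ be tame or locally simply connected. Then {\rm (F1)}, {\rm (F2)}, {\rm (F3)} and {\rm (F4)} are equivalent.
\end{theorem}

The second result determines the fundamental groups for which Wang's conclusion holds.

\begin{theorem}[Theorem \ref{thm-group} and Example \ref{ex-free}]\label{intro-2}
Let $A=KQ/I$ be a connected triangular algebra. If $\Pi_1(Q,I)$ is not a non-trivial free group, then each of {\rm (F1)--(F4)} holds if and only if $A$ is representation-finite. On the other hand, every non-trivial finitely generated free group is the fundamental group of a $\tau$-tilting finite, representation-infinite, locally simply connected algebra.
\end{theorem}

The closest earlier work on Theorem \ref{intro-1} is that of Mousavand and Paquette. They reduced the first conjecture to minimal $\tau$-tilting infinite algebras with almost all bricks faithful \cite{MP1}. They also obtained a lattice point outside the fan of a minimal algebra from a sequence of $\tau$-rigid modules whose endomorphism rings are assumed to grow subquadratically \cite{MP2}. We use their reduction and their idea of a limit of $g$-vectors, but we take the limit along bricks. The main new observation is that, over a minimal $\tau$-tilting infinite tame algebra, the second syzygies of large bricks have bounded dimension. Hence these bricks behave asymptotically like modules of projective dimension one, and no hypothesis on $\tau$-rigid modules is needed. We do not settle the two conjectures for arbitrary wild algebras, see Remark \ref{open}.

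Section 2 recalls coverings and critical algebras and introduces the positivity condition. Section 3 treats tame algebras and gives some applications. Section 4 treats triangular algebras by means of their universal coverings. The examples in Section 5 show the limits of the results in Section 4.

\section{Preliminaries}
Let $A=KQ/I$ with $I$ admissible and $Q_0=\{1,\dots,n\}$. We view $A$ as a category with $A(x,y)=e_xAe_y$, and compose paths from left to right. We write $P_i$, $I_i$, $S_i$ for the indecomposable projective, injective and simple modules, and $D$ for the $K$-dual. The dimensions of $\Hom$ and $\Ext^1$ are denoted by $\dhom$ and $\dext^1$. We use the following terms.
\begin{itemize}\setlength{\itemsep}{-2pt}
\item $A$ is triangular if $Q$ has no oriented cycle, and Schurian if $\dim A(x,y)\leqslant 1$ for all $x,y$. A module $M$ is thin if $\dim Me_x\leqslant 1$ for all $x$.
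\item A full subcategory is convex if it contains every path of $Q$ whose ends lie in it.
\item A subquotient of $A$ is an algebra $e(A/J)e$. A subquotient of a subquotient of $A$ is again a subquotient of $A$.
\end{itemize}

A relation $\sum_{i=1}^m\lambda_i\omega_i\in I$, with distinct parallel paths $\omega_i$, non-zero scalars $\lambda_i$ and $m\geqslant 2$, is minimal if no non-empty proper subsum lies in $I$. Homotopy of walks is generated by cancelling an arrow against its inverse and by exchanging two paths of a minimal relation. For connected $Q$, the homotopy classes of closed walks at a vertex form the fundamental group $\Pi_1(Q,I)$.

\begin{definition}
Let $A$ be a connected triangular algebra.
\begin{description}\setlength{\itemsep}{-2pt}
\item[(1)] (\cite{AS,Sk}) $A$ is simply connected if all its presentations have trivial fundamental group. It is strongly simply connected if all its connected convex subcategories are simply connected.
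\item[(2)] $A$ is locally simply connected if, for some presentation, every closed walk of length at most $7$ is null-homotopic.
\end{description}
\end{definition}

We need some standard facts on the universal Galois covering $p:\wt A=K\wt Q/\wt I\to A$ with group $\pi=\Pi_1(Q,I)$, see \cite{Ga,MV}. The bound quiver $(\wt Q,\wt I)$ is connected, locally finite and has trivial fundamental group. A closed walk of $Q$ lifts to a closed walk exactly when it is null-homotopic. The functor $p$ induces isomorphisms $\bigoplus_{py=b}\wt A(x,y)\simeq A(px,b)$, and dually. The push-down functor $F$ on finite-dimensional modules is exact and satisfies
\begin{equation}\label{push}
\Ext^i_A(FX,FY)\simeq\bigoplus_{h\in\pi}\Ext^i_{\wt A}(X,hY)\qquad(i\geqslant 0).
\end{equation}
If $\pi$ is torsion-free, then $F$ preserves indecomposability. Modules isomorphic to some $FX$ are called gradable.

\subsection{Critical algebras}
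A critical algebra is a concealed algebra of type $\wt{\mathbb D}_m$ or $\wt{\mathbb E}_6,\wt{\mathbb E}_7,\wt{\mathbb E}_8$. It is connected and tame, and it is representation-infinite while its proper convex subcategories are not.

\begin{proposition}\label{critical}
Let $A$ be a strongly simply connected algebra.
\begin{description}\setlength{\itemsep}{-2pt}
\item[(1)] {\rm(\cite{Bo})} If $A$ is representation-infinite, it has a critical convex subcategory.
\item[(2)] {\rm(\cite{BPS})} If $A$ is wild, it has a hypercritical convex subcategory. Such a subcategory is connected and wild, and has at most $10$ vertices.
\end{description}
\end{proposition}

\begin{remark}
In \cite{W}, statement (1) is applied to all simply connected algebras. It does not hold in that generality. The simply connected algebra of \cite[Example 2.3(4)]{W} has five vertices and a proper convex subcategory of type $\wt{\mathbb A}_3$, so it is representation-infinite and has no critical convex subcategory. Proposition \ref{free} below supplies the reduction to the strongly simply connected case.
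\end{remark}

\subsection{Cartan form}
We identify $K_0(\mathsf{proj}\,A)$ with $\mathbb Z^n$ through the basis $[P_i]$. For $g\in\mathbb R^n$ and a module $Y$, put $g(Y)=\sum_i g_i\dim Ye_i$. The Cartan form of $A$ is
\[
c_A(g)=\sum_{i,j}g_ig_j\dim e_iAe_j .
\]
Let $f:P^1\to P^0$ be a map of projective modules. Put $[f]=[P^0]-[P^1]$, $M_f=\Coker f$ and $N_f=\Ker\nu f$, where $\nu$ is the Nakayama functor. If $f$ is a minimal projective presentation, then $N_f=\tau M_f$. The map $f$ is presilting if
\[
\Hom_A(P^1,P^0)=f\circ\End_A(P^1)+\End_A(P^0)\circ f .
\]

\begin{lemma}\label{formula}
Let $g=[f]$ and let $Y$ be a module.
\begin{description}\setlength{\itemsep}{-2pt}
\item[(1)] $g(Y)=\dhom(M_f,Y)-\dhom(Y,N_f)$.
\item[(2)] $\dhom(DA,N_f)=\dim\Ker f$.
\item[(3)] $f$ is presilting if and only if $\Hom_A(M_f,N_f)=0$.
\item[(4)] $c_A(g)=g(M_f)-g(\Ker f)$.
\end{description}
\end{lemma}
\begin{proof}
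Since $\Hom_A(Y,\nu P)\simeq D\Hom_A(P,Y)$ for projective $P$, the map $\Hom_A(f,Y)$ has kernel $\Hom_A(M_f,Y)$ and cokernel $D\Hom_A(Y,N_f)$. This gives (1). For $Y=DA$ the map is $Df$, which gives (2). For $Y=M_f$ it is surjective exactly when $f$ is presilting, which gives (3). Finally, $c_A(g)=g(P^0)-g(P^1)$, which gives (4).
\end{proof}

For $g\in\mathbb Z^n$, put $P^0_g=\bigoplus_{g_i>0}P_i^{g_i}$ and $P^1_g=\bigoplus_{g_i<0}P_i^{-g_i}$. The algebra $A$ is $E$-finite if for every $g$ there is a presilting map $P^1_g\to P^0_g$. By \cite[Proposition 2.5]{AIR}, this is equivalent to every lattice point being the class of a two-term presilting complex, that is, lying in the $g$-vector fan.

\begin{definition}\label{def-positive}
Let
\[
\R_A=\{g\in\mathbb R^n\mid g(Y)\geqslant 0\text{ for every factor module $Y$ of $DA$}\}.
\]
We call $A$ \emph{positive} if $c_\Lambda(g)>0$ for every subquotient $\Lambda$ of $A$ and every $0\neq g\in\R_\Lambda$.
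\end{definition}

Only finitely many dimension vectors occur in this definition of $\R_A$, so it is a rational polyhedral cone.

\begin{lemma}\label{not-positive}
Generalized Kronecker algebras with at least two arrows, path algebras of Euclidean quivers without oriented cycles, and critical algebras are not positive.
\end{lemma}
\begin{proof}
Each of these algebras has a module $M\neq 0$ of projective dimension at most one with $\dhom(M,\tau M)\geqslant\dhom(M,M)$. In the first case, take an indecomposable module of dimension vector $(1,1)$. In the other cases, take a module in a homogeneous tube \cite[4.3]{Ri}. The minimal projective presentation $f$ of $M$ is injective, so $[f]\neq0$. By Lemma \ref{formula} (2), no non-zero factor module of $DA$ maps non-trivially to $N_f$, and so $[f]\in\R_A$ by (1). By (4) and (1), $c_A([f])=\dhom(M,M)-\dhom(M,\tau M)\leqslant 0$.
\end{proof}

\section{Tame algebras}
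In this section, we first prove the implications that hold for all algebras. Next, we give a sufficient condition for a minimal $\tau$-tilting infinite algebra not to be positive. Lastly, we verify this condition for tame algebras.

For an indecomposable module $M$, let $b(M)$ be the quotient of $M$ by the sum of the images of its non-invertible endomorphisms.

\begin{lemma}\label{known}
Let $A$ be an algebra.
\begin{description}\setlength{\itemsep}{-2pt}
\item[(1)] {\rm(\cite[Theorems 4.1, 4.2]{DIJ})} On isomorphism classes, $M\mapsto b(M)$ is an injection from indecomposable $\tau$-rigid modules to bricks. If $A$ is $\tau$-tilting finite, it is a bijection.
\item[(2)] {\rm(\cite[Theorem 5.5]{AIR})} Two-term presilting complexes with the same class in $K_0(\mathsf{proj}\,A)$ are homotopy equivalent.
\end{description}
\end{lemma}

\begin{lemma}\label{filtration}
Every module $Y$ has a finite filtration in which each successive quotient is a brick and is isomorphic to a factor module of $Y$.
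\end{lemma}
\begin{proof}
If $Y\neq0$ is not a brick, let $Y'$ be the image of a non-zero non-invertible endomorphism. Both $Y'$ and $Y/Y'$ are proper factor modules of $Y$, and we use induction.
\end{proof}

The second implication below is due to Mousavand and Paquette \cite[Theorem A]{MP5}. We include a short proof, which rests on the same dimension count as theirs.

\begin{proposition}\label{chain}
For every algebra $A$, we have {\rm (F1)}$\Rightarrow${\rm (F2)}$\Rightarrow${\rm (F3)}$\Rightarrow${\rm (F4)}.
\end{proposition}
\begin{proof}
The first implication follows from Lemma \ref{known} (1).

Assume (F2), fix $g\in\mathbb Z^n$, and put $V=\Hom_A(P^1_g,P^0_g)$. For a brick $B$, let
\[
Z_B=\{(f,\varphi)\in V\times\Hom_A(P^0_g,B)\mid\varphi\text{ is surjective and }\varphi f=0\}.
\]
If $Z_B$ is non-empty, it is a vector bundle with fibre $\Hom_A(P^1_g,\Ker\varphi)$ over an open subset of $\Hom_A(P^0_g,B)$. Hence it is irreducible of dimension $\dim V+g(B)$. Its fibre over $f\in V$ is the open set of surjections in $\Hom_A(M_f,B)$. Therefore, there is a dense open set $U_B\subseteq V$ such that, for $f\in U_B$, either $B$ is not a factor module of $M_f$ or $\dhom(M_f,B)=g(B)$. In the latter case, $\Hom_A(B,N_f)=0$ by Lemma \ref{formula} (1).

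Choose $f$ in the intersection of the $U_B$ over the finitely many bricks of dimension at most $\dim P^0_g$. Lemma \ref{filtration} gives $\Hom_A(M_f,N_f)=0$. Thus $f$ is presilting and (F3) holds.

Assume (F3). A presilting map remains presilting modulo an ideal, and $\add eA$ is equivalent to $\mathsf{proj}\,eAe$. So every subquotient of $A$ is $E$-finite, and it suffices to show that $c_A>0$ on $\R_A\setminus\{0\}$.

Let $0\neq g\in\R_A\cap\mathbb Z^n$, and let $f$ be presilting with $[f]=g$. Let $Y$ be the image of a map $DA\to N_f$. Then $\Hom_A(M_f,Y)=0$, so $0\leqslant g(Y)=-\dhom(Y,N_f)$, and $Y=0$. By Lemma \ref{formula}, $f$ is injective and $c_A(g)=\dhom(M_f,M_f)$. This is positive because $g\neq0$ forces $M_f\neq0$.

Thus $c_A$ is positive on the non-zero rational points of $\R_A$, and non-negative on $\R_A$. Suppose that $c_A(\theta)=0$ for some $0\neq\theta\in\R_A$. Let $L$ be the span of the face of $\R_A$ containing $\theta$ in its relative interior. Then $\theta$ is a local minimum of $c_A|_L$, so it lies in the radical $L_0$ of this quadratic form. Both $L$ and $L_0$ are rational subspaces. Rational points of $L_0$ close to $\theta$ are then non-zero rational zeros of $c_A$ in $\R_A$, a contradiction.
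\end{proof}

An algebra is minimal $\tau$-tilting infinite if it is $\tau$-tilting infinite and its proper factor algebras are not. Every $\tau$-tilting infinite algebra has such a factor algebra. Steps (a) and (b) in the next proof are versions of \cite[Theorems 6.1 and 1.4]{MP1}; we prove them in the form we need.

\begin{lemma}\label{minimal}
Let $\Lambda$ be minimal $\tau$-tilting infinite. Let $M_1,M_2,\dots$ be pairwise non-isomorphic indecomposable $\tau$-rigid $\Lambda$-modules, and put $B_k=b(M_k)$. Then $\dim B_k\to\infty$, and $\Hom_\Lambda(D\Lambda,B_k)=0$ for all large $k$.
\end{lemma}
\begin{proof}
(a) \emph{The dimensions tend to infinity.} Let $M=M_k$ and $B=B_k$, and let $g$ be the class of the minimal projective presentation of $M$. The kernel $X$ of $M\to B$ is generated by $M$. Hence $\Hom_\Lambda(X,\tau M)=0$ and $\Ext^1_\Lambda(M,X)=0$. Every map $M\to B$ therefore lifts to an endomorphism of $M$, and $\dhom(M,B)=1$. Since $\Hom_\Lambda(B,\tau M)=0$, we get $g(B)=1$.

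In the variety of modules with the dimension vector of $B$, the condition $\Hom_\Lambda(B',\tau M)=0$ is open. On this open set $\dhom(M,B')=1$, so the spaces $\Hom_\Lambda(M,B')$ form a line bundle. It follows that a non-zero map $M\to B'$ is surjective for all $B'$ near $B$. The nilpotent ideal $\rad\End_\Lambda(M)$ acts as zero on the line $\Hom_\Lambda(M,B')$. So this surjection factors through $B$, and $B'\simeq B$. Thus the orbit of $B$ is open. Each module variety has finitely many open orbits, and the $B_k$ are pairwise non-isomorphic. Hence $\dim B_k\to\infty$.

(b) \emph{Unfaithful bricks have bounded dimension.} An unfaithful module is killed by a minimal two-sided ideal. These ideals are the lines in the spaces
\[
J_{ij}=\{x\in e_i\Lambda e_j\mid x\,\rad\Lambda=(\rad\Lambda)\,x=0\},
\]
so they form a finite union $\mathcal P$ of projective spaces. They lie in $\rad\Lambda$, because by minimality $\Lambda$ has no simple block. For each $\lambda\in\mathcal P$, the algebra $\Lambda/\lambda$ is $\tau$-tilting finite.

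Fix $\lambda$, and lift the finitely many indecomposable two-term presilting complexes over $\Lambda/\lambda$ to maps $f_1,\dots,f_r$ of projective $\Lambda$-modules. Let $f:P^1\to P^0$ be a direct sum of some of the $f_t$. It is presilting modulo $\mu=Kx\in\mathcal P$ if and only if
\[
\Hom_\Lambda(P^1,P^0)=f\circ\End_\Lambda(P^1)+\End_\Lambda(P^0)\circ f+\Hom_\Lambda(P^1,P^0\mu).
\]
The last summand consists of the products of $x$ with scalar matrices of a fixed size, so this is an open condition on $\mu$. It does not depend on the positive multiplicities of the summands of $f$. Hence $\lambda$ has an open neighbourhood $U$ such that every direct sum of the $f_t$ which is presilting modulo $\lambda$ is presilting modulo all $\mu\in U$.

By Proposition \ref{chain} for $\Lambda/\lambda$, every element of $\mathbb Z^n$ is the class of such a direct sum. By Lemma \ref{known} (2), for $\mu\in U$ every indecomposable $\tau$-rigid $\Lambda/\mu$-module is a direct summand of some $\Coker(f_t\otimes_\Lambda\Lambda/\mu)$. By Lemma \ref{known} (1), the bricks over $\Lambda/\mu$ are factor modules of these modules. So their dimensions are bounded independently of $\mu\in U$. Finitely many such sets $U$ cover $\mathcal P$, which proves (b).

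(c) By (a) and (b), $B_k$ is faithful for large $k$, so there is a surjection $B_k^m\to D\Lambda$. A non-zero map $D\Lambda\to B_k$ would give a non-zero, hence invertible, composite $B_k\to D\Lambda\to B_k$. This is impossible once $\dim B_k>\dim\Lambda$.
\end{proof}

\begin{proposition}\label{criterion}
In the situation of Lemma \ref{minimal}, suppose that for each $j$,
\[
\dext^1_\Lambda(B_k,I_j/S_j)\big/\dim B_k\longrightarrow 0\qquad(k\to\infty).
\]
Then $\Lambda$ is not positive.
\end{proposition}
\begin{proof}
Let $f_k$ be a minimal projective presentation of $B_k$, so that $\Ker f_k=\Omega^2B_k$. Put $g_k=[f_k]$, $d_k=\dim B_k$ and $w_k=\dim\Omega^2B_k$. We have
\[
\Hom_\Lambda(\Omega^2B_k,S_j)\simeq\Ext^2_\Lambda(B_k,S_j)\simeq\Ext^1_\Lambda(B_k,I_j/S_j).
\]
The hypothesis therefore bounds the number of generators of $\Omega^2B_k$, and gives $w_k/d_k\to0$.

The entries of $g_k$ have absolute value at most $Cd_k$, with $C$ depending only on $\Lambda$. After passing to a subsequence, $g_k/d_k$ converges to some $\theta\in\mathbb R^n$. It is non-zero, since
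\[
\sum_i\theta_i\dim P_i=\lim_k\frac{d_k-w_k}{d_k}=1 .
\]
For a factor module $Y$ of $D\Lambda$, Lemma \ref{formula} (1) and (2) give
\[
g_k(Y)\geqslant-\dhom(Y,\tau B_k)\geqslant-\dhom(D\Lambda,\tau B_k)=-w_k .
\]
Hence $\theta\in\R_\Lambda$. Since $B_k$ is a brick, $g_k(B_k)\leqslant\dhom(B_k,B_k)=1$. By Lemma \ref{formula} (4),
\[
c_\Lambda(g_k)=g_k(B_k)-g_k(\Omega^2B_k)\leqslant 1+Cd_kw_k .
\]
Dividing by $d_k^2$ gives $c_\Lambda(\theta)\leqslant0$.
\end{proof}

Tameness enters through the next lemma. The construction is classical, and it is used for pairwise orthogonal bricks in \cite[Proposition 3.2]{MP4}. For us it is essential that non-zero maps $B\to Y_t$ are allowed.

\begin{lemma}\label{star}
Let $\Lambda$ be a tame algebra and $B$ a brick. Let $Y_1,\dots,Y_m$ be bricks such that $\Hom_\Lambda(Y_s,Y_t)=0$ for $s\neq t$ and $\Hom_\Lambda(Y_t,B)=0$ for all $t$. Then $\sum_t\dext^1_\Lambda(B,Y_t)\leqslant4$.
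\end{lemma}
\begin{proof}
We discard the $Y_t$ with $\Ext^1_\Lambda(B,Y_t)=0$. Let $\Delta$ be the quiver with vertices $0,1,\dots,m$ whose arrows $\alpha:0\to t$ index a basis $(\xi_\alpha)$ of $\Ext^1_\Lambda(B,Y_t)$. For a representation $V$ of $\Delta$, form the extension
\[
0\longrightarrow\bigoplus_{t\geqslant1}V_t\otimes Y_t\longrightarrow G(V)\longrightarrow V_0\otimes B\longrightarrow0
\]
with class $\sum_\alpha V_\alpha\otimes\xi_\alpha$. If we fix a cocycle for each $\xi_\alpha$, then $G$ is an exact $K$-linear functor. So it is given by tensoring with a bimodule that is finitely generated projective over $K\Delta$.

Since $\Hom_\Lambda(Y_t,B)=0$, a homomorphism $G(V)\to G(V')$ respects the displayed submodules. By the other assumptions, the induced maps on the two end terms are given by linear maps $V_t\to V'_t$ for $0\leqslant t\leqslant m$. These are compatible with the extension classes, which says that they form a morphism $V\to V'$. Thus $G(V)\simeq G(V')$ implies $V\simeq V'$. Moreover, $\End_\Lambda(G(V))\to\End_\Delta(V)$ is surjective with a kernel of square zero, so $G$ preserves indecomposability.

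If $\Delta$ had at least five arrows, it would be neither Dynkin nor Euclidean. Then $K\Delta$, and hence $\Lambda$, would be wild. This contradicts Drozd's theorem \cite{Dr} that no algebra is both tame and wild.
\end{proof}

We can now prove the first half of Theorem \ref{intro-1}.

\begin{theorem}\label{thm-tame}
For a tame algebra $A$, conditions {\rm (F1)--(F4)} are equivalent.
\end{theorem}
\begin{proof}
By Proposition \ref{chain}, it suffices to show that $A$ is not positive if it is $\tau$-tilting infinite. Let $\Lambda$ be a minimal $\tau$-tilting infinite factor algebra of $A$, which is again tame. Choose $B_k$ as in Lemma \ref{minimal}, with $k$ large. By Lemma \ref{filtration}, $I_j/S_j$ is filtered by at most $\dim\Lambda$ bricks $Y$, each a factor module of $D\Lambda$. Each satisfies $\Hom_\Lambda(Y,B_k)=0$, so $\dext^1_\Lambda(B_k,Y)\leqslant4$ by Lemma \ref{star}. Hence
\[
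\dext^1_\Lambda(B_k,I_j/S_j)\leqslant4\dim\Lambda .
\]
By Proposition \ref{criterion}, $\Lambda$ is not positive, and neither is $A$.
\end{proof}

\subsection{Some applications}
A generic brick is an infinite-dimensional module whose endomorphism ring is a division ring over which it has finite length. The second statement below is the tame case of the stable form of the conjecture \cite{Pf}.

\begin{corollary}
Let $A$ be tame and $\tau$-tilting infinite.
\begin{description}\setlength{\itemsep}{-2pt}
\item[(1)] $A$ has infinitely many bricks $B$ of one dimension with $\tau B\simeq B$.
\item[(2)] $A$ has infinitely many modules of one dimension that are stable for a common integral weight. In particular, it has infinitely many pairwise Hom-orthogonal bricks.
\item[(3)] $A$ has a generic brick.
\end{description}
\end{corollary}
\begin{proof}
By Theorem \ref{thm-tame}, $A$ fails (F2) and (F3). Over a tame algebra, almost all indecomposable modules $X$ of a given dimension satisfy $\tau X\simeq X$ \cite{CB}, which gives (1). Statement (2) holds for every algebra that fails (F3) \cite[Theorem A]{MP5}. A tame algebra has a generic brick if and only if it fails (F2) \cite{BaPS}, which gives (3).
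\end{proof}

\begin{corollary}
A tame algebra is $\tau$-tilting finite if and only if $\Ext^1_A(B,B)=0$ for all but finitely many bricks $B$.
\end{corollary}
\begin{proof}
Modules without self-extensions have open orbits, so there are finitely many in each dimension. Thus the condition implies (F2). The converse is clear from Lemma \ref{known} (1).
\end{proof}

\section{Locally simply connected algebras}
In this section, $A=KQ/I$ is connected and triangular, and $p:\wt A\to A$ is its universal covering, with group $\pi$. We show that positivity makes $\pi$ free. If $A$ is also locally simply connected, it makes $\wt A$ tame, and we can apply Lemma \ref{star} in $\wt A$.

\subsection{Fundamental groups}
The topological method here goes back to Bretscher and Gabriel \cite{BG}. Let $\Gamma$ be a Schurian triangular bound quiver category. Let $\Sigma(\Gamma)$ be the simplicial complex whose simplices are the sets of distinct vertices $x_0,\dots,x_r$ that can be ordered so that $\Gamma(x_0,x_1)\cdots\Gamma(x_{r-1},x_r)\neq0$.

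In any presentation of $\Gamma$, the paths in a minimal relation are non-zero and parallel. Conversely, any two distinct non-zero parallel paths form a minimal relation. Send each arrow to the corresponding edge, and each edge $\{x,y\}$ to a non-zero path between $x$ and $y$. For connected $\Gamma$, these assignments induce mutually inverse isomorphisms between the fundamental group of the presentation and $\pi_1\Sigma(\Gamma)$. In particular, this group does not depend on the presentation.

For a vertex $s$, let $L(s)$ be the set of vertices $x\neq s$ with $\Gamma(s,x)\neq0$. It is partially ordered by $x\leqslant y$ if $\Gamma(s,x)\Gamma(x,y)\neq0$.

\begin{lemma}\label{link}
If $A$ is positive, then $A$ and $\wt A$ are Schurian. Moreover, for a vertex $s$ of $A$ or $\wt A$ and a full subposet $L$ of $L(s)$, each component of the order complex of $L$ is simply connected. The same holds for the dually defined posets.
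\end{lemma}
\begin{proof}
If $\dim A(x,y)\geqslant2$, the full subcategory on $x,y$ is a generalized Kronecker algebra, contrary to Lemma \ref{not-positive}. So $A$ is Schurian, and so is $\wt A$. For a vertex $s$ of $\wt A$, the covering property shows that $p$ induces an isomorphism of posets $L(s)\simeq L(ps)$. We may therefore assume that $s$ is a vertex of $A$.

The image of $A$ in $\End_K(P_s)$ is spanned by the matrix units indexed by the pairs $x\leqslant y$ in $L(s)\cup\{s\}$, where $s$ is the least element. Hence the incidence algebra of every full subposet of $L(s)$ is a subquotient of $A$.

Suppose that the order complex of $L$ has a closed edge path which is not null-homotopic, and take one of minimal length. Its length is at least four, since three pairwise comparable elements form a chain. Non-consecutive vertices on it are distinct and incomparable, since otherwise it would split into two shorter closed paths. So the path goes up and down alternately. The incidence algebra of its vertex set is then the path algebra of a quiver of type $\wt{\mathbb A}$, contrary to Lemma \ref{not-positive}. For the dual posets, use $I_s$ in place of $P_s$.
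\end{proof}

\begin{proposition}\label{free}
If $A$ is positive, then $\pi$ is a free group, and every finite connected convex subcategory of $\wt A$ is strongly simply connected.
\end{proposition}
\begin{proof}
Let $\Gamma$ be a finite convex subcategory of $A$ or $\wt A$, and let $s$ be a source of $\Gamma$. Then $\Sigma(\Gamma)$ is obtained from $\Sigma(\Gamma\setminus s)$ by attaching a cone over the order complex of $L(s)\cap\Gamma$. We apply Lemma \ref{link} and van Kampen's theorem. The fundamental group of the component of $s$ is the free product of a free group with the fundamental groups of the components of $\Sigma(\Gamma\setminus s)$ met by the cone. The same holds if $s$ is a sink. By induction, $\pi\simeq\pi_1\Sigma(A)$ is free.

Now let $\Gamma'\subsetneq\Gamma$ be finite convex subcategories of $\wt A$. A vertex of $\Gamma\setminus\Gamma'$ cannot have both a predecessor and a successor in $\Gamma'$. So some source or sink of $\Gamma$ lies outside $\Gamma'$. Deleting such vertices one at a time, we see that $\Sigma(\Gamma')\subseteq\Sigma(\Gamma)$ is injective on the fundamental group of each component.

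The quiver $\wt Q$ is locally finite and its paths have length less than $n$. Hence every finite set of vertices lies in a finite connected convex subcategory. Since $\Sigma(\wt A)$ is simply connected, every loop in $\Sigma(\Gamma')$ is null-homotopic in some $\Sigma(\Gamma)$, and therefore in $\Sigma(\Gamma')$. So all finite connected convex subcategories of $\wt A$ are simply connected, and hence strongly simply connected.
\end{proof}

\begin{theorem}\label{thm-group}
Let $A=KQ/I$ be a connected triangular algebra such that $\Pi_1(Q,I)$ is not a non-trivial free group. Then each of {\rm (F1)--(F4)} holds if and only if $A$ is representation-finite.
\end{theorem}
\begin{proof}
A representation-finite algebra satisfies (F1), and hence all four conditions. Conversely, assume (F4). By Proposition \ref{free}, $\pi$ is free and therefore trivial, and $A=\wt A$ is strongly simply connected. By Lemma \ref{not-positive}, it has no critical convex subcategory. So it is representation-finite by Proposition \ref{critical} (1).
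\end{proof}

\begin{corollary}
A connected triangular algebra $A$ with $\mathsf{HH}^1(A)=0$ is $\tau$-tilting finite if and only if it is representation-finite.
\end{corollary}
\begin{proof}
The group of homomorphisms from $\Pi_1(Q,I)$ to the additive group of $K$ embeds in $\mathsf{HH}^1(A)$ by \cite{AP}. So $\Pi_1(Q,I)$ is not a non-trivial free group.
\end{proof}

\subsection{Universal coverings}
We say that $\wt A$ is tame if all its finite connected convex subcategories are tame.

\begin{proposition}\label{cover-tame}
Suppose that $A$ is positive and that every closed walk of length at most $7$ is null-homotopic in $(Q,I)$. Then $\wt A$ is tame.
\end{proposition}
\begin{proof}
Suppose not. By Propositions \ref{free} and \ref{critical} (2), $\wt A$ has a wild, strongly simply connected, convex subcategory $H$ with at most $10$ vertices. By Proposition \ref{critical} (1), $H$ has a critical convex subcategory $C$. Since $C$ is tame, $C\neq H$, and so $C$ has at most $9$ vertices.

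The underlying graph of $C$ is not a path, because $C$ is representation-infinite. It has no multiple edges, so any two of its vertices are joined by a walk of length at most $7$. If two distinct vertices of $C$ had the same image under $p$, the image of such a walk would be a closed walk that is not null-homotopic. Hence $p$ identifies the quiver of $C$ with a subquiver of $Q$.

Sending all other vertices and arrows to zero defines a surjection $KQ\to C$. We check that it kills $I$, which is spanned by the elements $p(\rho)$ with $\rho\in\wt I(x,y)$. Suppose that some path of $p(\rho)$ lies in the subquiver. After translating $\rho$ by an element of $\pi$, we may assume that $x,y\in C$. By convexity, all paths of $\rho$ lie in $C$, so $p(\rho)$ is sent to $\rho$, which is zero in $C$. Thus $C$ is a factor algebra of $A$, contrary to Lemma \ref{not-positive}.
\end{proof}

Step (a) in the next proof follows the argument of Paquette, Prasad and Wehlau \cite[Proposition C]{PPW} that mutation preserves gradability.

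\begin{proposition}\label{descent}
If $A$ is positive and $\wt A$ is tame, then $A$ is $\tau$-tilting finite.
\end{proposition}
\begin{proof}
Suppose not, and let $\Lambda$ be a minimal $\tau$-tilting infinite factor algebra of $A$. We regard $\Lambda$-modules as $A$-modules. Since $\pi$ is free, $F$ preserves indecomposability, and so direct summands of gradable modules are gradable. A submodule of a thin module is the sum of some of its one-dimensional vertex spaces. So all submodules and factor modules of a thin gradable module are gradable. As $A$ is Schurian, its indecomposable projective and injective modules are thin and gradable. Hence the same holds for the $\Lambda$-modules $P_j$, $I_j$ and $I_j/S_j$.

(a) \emph{There are infinitely many gradable indecomposable $\tau$-rigid $\Lambda$-modules.} Let $M\oplus N$ be a gradable support $\tau$-tilting $\Lambda$-module which has a left mutation at the indecomposable summand $M$. By \cite[Theorem 2.30]{AIR}, the new summand, if there is one, is a direct summand of the cokernel of a minimal left $\add N$-approximation of $M$. It is then a direct summand of the cokernel of any left $\add N$-approximation.

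Write $M=F\wt M$ and $N=F\wt N$. By \eqref{push}, $\Hom_A(M,N)$ has a basis given by maps $\wt M\to h_i\wt N$. Together they form a map $u:\wt M\to\bigoplus_ih_i\wt N$ such that $Fu$ is a left $\add N$-approximation. Its cokernel $F(\Coker u)$ is gradable. Hence all modules obtained from $\Lambda$ by successive left mutations are gradable.

If $T>T'$ are support $\tau$-tilting modules, some left mutation of $T$ is $\geqslant T'$ \cite[Theorem 2.35]{AIR}. So if only finitely many modules were obtained from $\Lambda$ in this way, they would include all basic support $\tau$-tilting modules. This contradicts the choice of $\Lambda$, and proves (a).

(b) \emph{If $M=F\wt M$ is indecomposable, then $b(M)$ is gradable.} The local ring $\End_A(M)$ is $\pi$-graded by \eqref{push}. A homogeneous element of degree $h\neq1$ is nilpotent, because $h$ has infinite order and only finitely many degrees occur. These elements, together with the radical of $\End_{\wt A}(\wt M)$, span a subspace of codimension one inside the radical. So the radical is spanned by homogeneous elements. The sum of their images is the push-down of a submodule of $\wt M$, which proves (b).

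(c) Apply Lemma \ref{minimal} to the modules from (a). For large $k$, write $B_k=F\wt B$, so that $\wt B$ is a brick. Let $Y=F\wt Y$ be an indecomposable direct summand of the $\Lambda$-module $I_j/S_j$. Since $Y$ is thin, the translates $h\wt Y$ are bricks with pairwise disjoint supports. Since $Y$ is a factor module of $D\Lambda$, we have $\Hom_A(Y,B_k)=0$. By \eqref{push}, $\Hom_{\wt A}(h\wt Y,\wt B)=0$ for all $h$.

Choose a finite connected convex subcategory of $\wt A$ containing the supports of $\wt B$ and of the finitely many $h\wt Y$ with $\Ext^1_{\wt A}(\wt B,h\wt Y)\neq0$. It is tame, and its modules are closed under extensions among $\wt A$-modules. Lemma \ref{star} and \eqref{push} give
\[
\dext^1_\Lambda(B_k,Y)\leqslant\dext^1_A(B_k,Y)=\sum_{h\in\pi}\dext^1_{\wt A}(\wt B,h\wt Y)\leqslant4 .
\]
Hence $\dext^1_\Lambda(B_k,I_j/S_j)\leqslant4n$. By Proposition \ref{criterion}, $\Lambda$ is not positive, a contradiction.
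\end{proof}

\begin{theorem}\label{thm-local}
For a locally simply connected algebra $A$, conditions {\rm (F1)--(F4)} are equivalent. If they hold, the universal covering of $A$ is tame.
\end{theorem}
\begin{proof}
Combine Propositions \ref{chain}, \ref{cover-tame} and \ref{descent}.
\end{proof}

\begin{remark}\label{open}
We do not know whether (F4) implies (F1) for all algebras. A counterexample would have a wild minimal $\tau$-tilting infinite factor algebra for which the hypothesis of Proposition \ref{criterion} fails. A connected triangular counterexample would, in addition, have a wild universal covering and a closed walk of length at most $7$ that is not null-homotopic.
\end{remark}

\section{An example}
We show that the condition on the group in Theorem \ref{thm-group} and the number $7$ in Proposition \ref{cover-tame} cannot be improved. The construction is the familiar gluing of a source and a sink into a node, see for instance \cite[Section 3]{MP1}.

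Let $\Delta$ be a tree, oriented so that every vertex is a source or a sink. Let $a$ be a source and $z$ a sink at distance $\ell\geqslant3$. Let $Q$ be obtained by identifying $a$ and $z$ to one vertex $v$, and let $A(\Delta,a,z)$ be the quotient of $KQ$ by all paths of length two. This algebra is triangular, and its fundamental group is $\mathbb Z$. The shortest closed walk that is not null-homotopic has length $\ell$. The separated quiver is $\Delta$ together with isolated vertices, so the algebra has the same representation type as $K\Delta$.

Let $M$ be a brick and put $U=(\rad M)e_v$. If $0\neq U\neq Me_v$, then $S_v$ is both a factor module and a proper submodule of $M$, which is impossible. If $U=0$, the arrows ending at $v$ act as zero. If $U=Me_v$, the arrows starting at $v$ act as zero. So $M$ is a representation of $\Delta\setminus z$ or of $\Delta\setminus a$. It follows that $A(\Delta,a,z)$ is $\tau$-tilting finite whenever both of these are disjoint unions of Dynkin quivers.

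\begin{example}\label{ex-free}
Let $\Delta$ be of type $\wt{\mathbb D}_{11}$, and let $a$ and $z$ be leaves at opposite ends. Then $\ell=9$, and both $\Delta\setminus a$ and $\Delta\setminus z$ are of type $\mathbb D_{11}$. So $A(\Delta,a,z)$ is locally simply connected, $\tau$-tilting finite and representation-infinite.

Now take $r\geqslant 1$ copies of its quiver, identify a sink of each copy with a source of the next, and again divide by all paths of length two. The argument above, applied at the new vertices, shows that every brick is supported on one copy. The resulting algebra has the same three properties, and its fundamental group is free of rank $r$. This completes the proof of Theorem \ref{intro-2}.
\end{example}

\begin{example}
Let $\Delta$ be the wild tree with three arms of $1$, $2$ and $6$ vertices attached to a central vertex. Let $a$ be the end of the second arm, and let $z$ be the fifth vertex of the third arm. Then $\ell=7$, the quiver $\Delta\setminus a$ is of type $\mathbb D_9$, and $\Delta\setminus z$ is of type $\mathbb E_8\sqcup\mathbb A_1$. So $A(\Delta,a,z)$ is $\tau$-tilting finite, and all its closed walks of length at most $6$ are null-homotopic. However, its universal covering contains the wild algebra $K\Delta$ as a convex subcategory.
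\end{example}

\begin{thebibliography}{99}\setlength{\itemsep}{0pt}
\bibitem{AIR} T. Adachi, O. Iyama and I. Reiten, $\tau$-tilting theory. Compos. Math. 150 (2014), 415--452.
\bibitem{AP} I. Assem and J. A. de la Pe\~na, The fundamental groups of a triangular algebra. Comm. Algebra 24 (1996), 187--208.
\bibitem{AS} I. Assem and A. Skowro\'nski, On some classes of simply connected algebras. Proc. London Math. Soc. 56 (1988), 417--450.
\bibitem{BaPS} R. Bautista, E. P\'erez and L. Salmer\'on, On generic bricks over tame algebras. arXiv:2408.16127.
\bibitem{Bo} K. Bongartz, A criterion for finite representation type. Math. Ann. 269 (1984), 1--12.
\bibitem{BG} O. Bretscher and P. Gabriel, The standard form of a representation-finite algebra. Bull. Soc. Math. France 111 (1983), 21--40.
\bibitem{BPS} T. Br\"ustle, J. A. de la Pe\~na and A. Skowro\'nski, Tame algebras and Tits quadratic forms. Adv. Math. 226 (2011), 887--951.
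\bibitem{CB} W. Crawley-Boevey, On tame algebras and bocses. Proc. London Math. Soc. 56 (1988), 451--483.
\bibitem{De} L. Demonet, Combinatorics of mutations in representation theory. Habilitation thesis, 2017.
\bibitem{DIJ} L. Demonet, O. Iyama and G. Jasso, $\tau$-tilting finite algebras, bricks, and $g$-vectors. Int. Math. Res. Not. (2019), 852--892.
\bibitem{Dr} Yu. A. Drozd, Tame and wild matrix problems. Lecture Notes in Math. 832, Springer, 1980, 242--258.
\bibitem{Ga} P. Gabriel, The universal cover of a representation-finite algebra. Lecture Notes in Math. 903, Springer, 1981, 68--105.
\bibitem{GL} M. Garcia and L. Lavou\'e, Brick-finite skew-gentle algebras are representation-finite. arXiv:2601.01744.
\bibitem{MV} R. Mart\'inez-Villa and J. A. de la Pe\~na, The universal cover of a quiver with relations. J. Pure Appl. Algebra 30 (1983), 277--292.
\bibitem{Mo} K. Mousavand, $\tau$-tilting finiteness of non-distributive algebras and their module varieties. arXiv:1910.02251.
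\bibitem{MP1} K. Mousavand and C. Paquette, Minimal ($\tau$-)tilting infinite algebras. Nagoya Math. J. 249 (2023), 221--238.
\bibitem{MP2} K. Mousavand and C. Paquette, Geometric interactions between bricks and $\tau$-rigidity. arXiv:2311.14863.
\bibitem{MP3} K. Mousavand and C. Paquette, On the bricks (Schur representations) of finite dimensional algebras. arXiv:2508.11789.
\bibitem{MP4} K. Mousavand and C. Paquette, Brick infinite algebras admit infinitely many non-$\tau$-rigid bricks. arXiv:2606.27063.
\bibitem{MP5} K. Mousavand and C. Paquette, A proof of the second brick-Brauer--Thrall conjecture for $E$-infinite algebras. arXiv:2609.31417.
\bibitem{PPW} C. Paquette, D. Prasad and D. Wehlau, Galois coverings, $\tau$-rigidity and mutations. arXiv:2410.21592.
\bibitem{Pf} C. Pfeifer, Remarks on $\tau$-tilted versions of the second Brauer--Thrall conjecture. arXiv:2308.09576.
\bibitem{Pl} P.-G. Plamondon, $\tau$-tilting finite gentle algebras are representation-finite. Pacific J. Math. 302 (2019), 709--716.
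\bibitem{Ri} C. M. Ringel, Tame algebras and integral quadratic forms. Lecture Notes in Math. 1099, Springer, 1984.
\bibitem{Sc} K. Schlegel, Infinite $\tau$-tilting theory. arXiv:2606.23297.
\bibitem{STV} S. Schroll, H. Treffinger and Y. Valdivieso, On band modules and $\tau$-tilting finiteness. Math. Z. 299 (2021), 2405--2417.
\bibitem{Sk} A. Skowro\'nski, Simply connected algebras and Hochschild cohomologies. CMS Conf. Proc. 14 (1993), 431--447.
\bibitem{W} Q. Wang, On $\tau$-tilting finite simply connected algebras. arXiv:1910.01937.
\bibitem{Z} S. Zito, $\tau$-tilting finite cluster-tilted algebras. Proc. Edinb. Math. Soc. 63 (2020), 950--955.
\end{thebibliography}
\end{document}
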